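# Multifractal spectra: a complete characterization, and the impossibility of a universal formalism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which maps are multifractal spectra of functions, of homogeneous functions, of measures and of homogeneous measures, in every dimension. This answers questions of Buczolich and Seuret. We also determine which pairs consisting of a spectrum and a scaling function occur. Finally, we show that no Borel procedure, even a randomized one, computes the spectrum or decides whether the multifractal formalism holds. In particular, the detection problem of Esser and Vedel has no complete solution.

## 1. Introduction

Multifractal analysis attaches two objects to a function or a measure. The spectrum describes the geometry of its singularities, and the scaling function can be estimated from data. We address three questions.

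1. Which maps are spectra?
2. What does the scaling function imply about the spectrum?
3. Can some better procedure compute the spectrum, or at least detect when the usual estimate is wrong?

### 1.1 Definitions

We use the supremum norm on $\mathbb R^d$, and $B(x,r)$ is the closed ball. Hausdorff dimension is denoted by $\dim$, with $\dim\emptyset=-\infty$.

For a locally bounded function $f$, the exponent $h_f(x)\in[0,\infty]$ is the supremum of the $h\ge0$ such that $f(y)-P(y-x)=O(|y-x|^h)$ for some polynomial $P$. For a compactly supported probability measure $\mu$ and $x\in\operatorname{supp}\mu$, put $h_\mu(x)=\liminf_{r\to0}\log\mu(B(x,r))/\log r$. The **spectra** are
$$D_f(h)=\dim\{h_f=h\},\qquad D_\mu(h)=\dim\{x\in\operatorname{supp}\mu:h_\mu(x)=h\},\qquad h\in[0,\infty].$$
A function is **homogeneous** if these dimensions do not change when the level sets are intersected with any nonempty open set. For a measure, we require this for every open set meeting the support.

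On the torus $\mathbb T^d$, fix a periodized Meyer wavelet basis with the $L^\infty$ normalization. Let $\Lambda_j$ be the set of dyadic cubes of side $2^{-j}$, and let $\lambda_j(x)\in\Lambda_j$ contain $x$. The **leader** $\ell_\lambda$ is the supremum of the moduli of the wavelet coefficients indexed by cubes contained in $3\lambda$.

Call $f$ **bi-Hölder** if $C^{-1}2^{-Bj}\le\ell_\lambda\le C2^{-Aj}$ for all $j$ and all $\lambda\in\Lambda_j$, with constants $A,B,C>0$. Then, by [J3],
$$h_f(x)=\liminf_{j\to\infty}\Big(-\frac1j\log_2\ell_{\lambda_j(x)}\Big).\tag{1}$$
The scaling function, Legendre spectrum and large deviation spectrum are
$$\eta_f(q)=\liminf_{j\to\infty}\Big(-\frac1j\log_2\Big(2^{-dj}\sum_{\lambda\in\Lambda_j}\ell_\lambda^q\Big)\Big),\qquad L_f(h)=\inf_{q\in\mathbb R}\big(d+qh-\eta_f(q)\big),$$
$$\rho_f(h)=\lim_{\varepsilon\to0}\limsup_{j\to\infty}\frac1j\log_2\#\{\lambda\in\Lambda_j:2^{-(h+\varepsilon)j}\le\ell_\lambda<2^{-(h-\varepsilon)j}\}.$$
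One has $D_f\le\rho_f\le L_f$, and $\rho_f$ is upper semicontinuous [J3, BEJ]. The **multifractal formalism** is the assertion that equality holds.

The map $L_f$ belongs to the class $\mathcal L_{\rm fun}$ of maps that are concave, continuous and nonnegative on a compact interval $[a,b]\subset(0,\infty)$, have maximum $d$, and equal $-\infty$ elsewhere.

For a measure, let $S_\mu(q,r)=\sup\sum_i\mu(B_i)^q$, over families of disjoint balls of radius $r$ centred in $\operatorname{supp}\mu$. The $L^q$-spectrum is $\tau_\mu(q)=\liminf_{r\to0}\log S_\mu(q,r)/\log r$.

Let $\mathcal L_{\rm meas}$ be the class of maps $L$ that are concave and continuous on a compact interval $[a,b]\subset[0,\infty)$, satisfy $0\le L(h)\le\min(h,d)$ there, have a fixed point, and equal $-\infty$ elsewhere. Every everywhere finite $L^q$-spectrum has the form
$$\tau_L(q)=\min_h\,(qh-L(h))$$
with $L\in\mathcal L_{\rm meas}$, and then $D_\mu\le L$; see [Ba, §1].

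### 1.2 Previous results

Only sufficient conditions for being a spectrum were known.

- Jaffard [J1] realized by functions all countable suprema of maps that are constant on an interval and $-\infty$ elsewhere.
- Buczolich and Seuret [BuS] obtained analogues for measures and for homogeneous objects when $d=1$.
- Barral [Ba] realized by homogeneous measures every upper semicontinuous $\sigma$ with closed domain, $\sigma(h)\le\min(h,d)$, and a fixed point. He also realized every admissible $L^q$-spectrum by a measure satisfying the formalism, and transferred these results to functions.
- Barral and Seuret [BaS2] obtained fully supported and Baire-generic realizations of concave spectra.

A characterization is asked for in [BuS, Questions 1–3 and 5]. It is also the subject of the first two problems in Seuret's survey [Se, §1].

Esser and Vedel [EV] constructed lacunary wavelet series with $D_f\ne\rho_f$. They asked whether computable quantities can detect such an overestimation. For *$\alpha$-sparse* series, whose coefficients of generation $j$ are $0$ or $2^{-\alpha j}$, they gave a randomized test that detects some failures but not all.

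### 1.3 Results

Throughout, $\sigma:[0,\infty]\to\{-\infty\}\cup[0,d]$ and $\operatorname{dom}\sigma=\{\sigma\ge0\}$. The map $\sigma$ is **upper semianalytic** if every set $\{\sigma\ge s\}$ is analytic (Suslin). Every Borel map has this property.

**Theorem A (functions).** *The map $\sigma$ is the spectrum of a locally bounded function on $\mathbb R^d$ if and only if*

1. *$\sigma$ is upper semianalytic, and*
2. *$\sigma$ takes the value $d$, or $\operatorname{dom}\sigma$ is uncountable.*

*It is the spectrum of a homogeneous function if and only if, in addition, $\operatorname{dom}\sigma$ has a least element. In both cases the function can be taken continuous.*

Taking $\sigma(\infty)=d$ shows that on finite exponents every upper semianalytic map occurs. In particular, the spectrum of a continuous function need not be Borel.

**Theorem B (measures).** *The map $\sigma$ is the spectrum of a compactly supported probability measure on $\mathbb R^d$ if and only if*

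1. *$\sigma$ is upper semianalytic and $\sigma(h)\le h$ for all $h$, and*
2. *$\sigma$ has a fixed point, or $\operatorname{dom}\sigma\cap[0,d]$ is uncountable.*

*It is the spectrum of a homogeneous measure if and only if, in addition, $\operatorname{dom}\sigma$ has a least element $\alpha$. If moreover $\sigma(d)=d$ and $[\alpha,d]\subset\operatorname{dom}\sigma$, the homogeneous measure can be taken nonatomic with support $[0,1]^d$.*

For $d=1$, the condition $[\alpha,1]\subset\operatorname{dom}\sigma$ in the last assertion is necessary, by the Darboux theorem of [BuS].

**Theorem C (spectrum and scaling function together).**

1. *Let $L\in\mathcal L_{\rm fun}$. There is a bi-Hölder $f$ with $L_f=L$ and $D_f=\sigma$ if and only if $\sigma$ is upper semianalytic, $\sigma\le L$, and either $\sigma$ takes the value $d$ or $\operatorname{dom}\sigma\cap\{L=d\}$ is uncountable. One can then also arrange $\rho_f=L$. If $\operatorname{dom}\sigma=\operatorname{dom}L$, one can take $f$ homogeneous.*
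2. *Let $L\in\mathcal L_{\rm meas}$. There is a measure with $\tau_\mu=\tau_L$ and $D_\mu=\sigma$ if and only if $\sigma$ is upper semianalytic, $\sigma\le L$, and either $\sigma$ has a fixed point or $\operatorname{dom}\sigma$ contains uncountably many fixed points of $L$.*

For the last theorem, give $C(\mathbb T^d)$ the uniform topology and probability measures the weak topology. Say that a class $\mathcal M$ **cannot be separated** from a class $\mathcal N$ if no coanalytic set, and in particular no Borel set, contains $\mathcal M$ and is disjoint from $\mathcal N$.

**Theorem D (no universal formalism).** *In each of the following cases, $\mathcal M$ cannot be separated from $\mathcal N$.*

1. *Let $L\in\mathcal L_{\rm fun}$ have domain $[a,b]$ and first reach the value $d$ at $h_0>a$. Among bi-Hölder functions with $\rho_f=L_f=L$, let $\mathcal M$ consist of those with $D_f=L$, and $\mathcal N$ of those with $h_f\ge h_0$ everywhere.*
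2. *For the same $L$, among homogeneous bi-Hölder functions with $\rho_f=L_f=L$, let $\mathcal M$ consist of those with $D_f=L$, and $\mathcal N$ of those with $D_f=0$ on $[a,h_0)$.*
3. *Let $L\in\mathcal L_{\rm meas}$ have domain $[a,b]$ and a fixed point $h_0>a>0$. Among measures with $\tau_\mu=\tau_L$, let $\mathcal M$ consist of those with $D_\mu=L$, and $\mathcal N$ of those with $h_\mu\ge h_0$ everywhere.*
4. *Let $d=1$, $\alpha>0$ and $0<s<1$. Among $\alpha$-sparse series with $\rho_f(\alpha)=s$, let $\mathcal M$ consist of those with $D_f(\alpha)=s$, and $\mathcal N$ of those with $h_f\equiv\infty$.*

Any quantity obtained from wavelet coefficients or point values by countably many arithmetic operations, comparisons, suprema and limits is a Borel function of $f$. So the following corollary applies to every formula of this kind.

**Corollary E.** *Let $L$ and $h_0$ be as in case 1. Let $\Phi(f,h)$ be a Borel map with $\Phi(f,\cdot)\ge D_f$ for all bi-Hölder $f$. Then some bi-Hölder $f$ has $\Phi(f,\cdot)\ge L$ although $h_f\ge h_0$ everywhere. If $h_0=b$, this $f$ has constant exponent.*

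*Moreover, in each of the four cases, no randomized Borel test distinguishes $\mathcal M$ from $\mathcal N$ with success probability greater than $1/2$ on every input.*

*Proof.* The set $\{f:\Phi(f,h)\ge L(h)\text{ for all }h\}$ is coanalytic and contains $\mathcal M$, so it meets $\mathcal N$. A randomized test is a Borel set $R$ of pairs $(f,\omega)$, with $\omega$ in a standard probability space. The set $\{f:\mathbb P((f,\omega)\in R)>1/2\}$ is then Borel. ∎

We do not classify fully supported measures with $\sigma(d)<d$. Nor do we classify the homogeneous pairs in Theorem C beyond the stated case.

## 2. Necessity in Theorems A, B and C

**Lemma 1.** *For $t\ge0$, the sets $\{h_f>t\}$ and $\{x\in\operatorname{supp}\mu:h_\mu(x)>t\}$ are $F_\sigma$.*

*Proof.* Let $F_{h,M}$ be the set of $x$ for which some polynomial $P$, of degree at most $h$ and with coefficients bounded by $M$, satisfies
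$$|f(y)-P(y-x)|\le M|y-x|^h\quad\text{whenever }|y-x|<1/M.$$
This set is closed, by compactness of the set of polynomials. The set $\{h_f>t\}$ is the union of the $F_{h,M}$ over rational $h>t$ and integers $M\ge1$. For $\mu$, use the closed sets on which $\mu(\operatorname{int}B(x,r))\le Mr^h$ for all $r\le1$. ∎

**Upper semianalyticity.** This argument is standard; compare [MM]. Let $g$ be $h_f$ or $h_\mu$. It is Borel, so its range is analytic.

Let $s\ge0$. By Frostman's theorem [Ma, Ch. 8], $\dim g^{-1}(h)>s$ if and only if some probability measure $m$ satisfies $m(g^{-1}(h))=1$ and has finite $t$-energy for some rational $t>s$. These conditions are Borel in $(h,m)$, by [Ke, 17.25]. Projecting, we see that $\{h:\dim g^{-1}(h)>s\}$ is analytic. Countable intersections handle the non-strict inequalities.

**The least element.** Suppose the object is homogeneous with spectrum $\sigma$, and let $\alpha=\inf\operatorname{dom}\sigma$. For every $t>\alpha$, the set $\{g\le t\}$ is a dense $G_\delta$ in $\mathbb R^d$ or in $\operatorname{supp}\mu$. By Baire's theorem, $g$ takes the value $\alpha$.

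**The alternative for functions.** If $h_f$ takes only countably many values on a set of full Lebesgue measure, some level set has positive measure, hence dimension $d$. This proves the necessity of A(2).

For C(1) it remains to show that $L(h_f(x))=d$ almost everywhere. If $L(h)<d$, then $\rho_f(h)<d$. So for some $\varepsilon>0$ and all large $j$, at most $2^{(d-\varepsilon)j}$ cubes are counted in the definition of $\rho_f(h)$. By (1) and the Borel–Cantelli lemma, $|h_f-h|\ge\varepsilon$ almost everywhere. Countably many such intervals $(h-\varepsilon,h+\varepsilon)$ cover $\{h<\infty:L(h)<d\}$, and $h_f$ is finite.

**The alternative for measures.** We use three standard facts [Fa, Ch. 10]: $D_\mu(h)\le h$; $h_\mu\le d$ holds $\mu$-almost everywhere; and $\mu\{h_\mu=h\}>0$ implies $D_\mu(h)\ge h$. So if $\operatorname{dom}D_\mu\cap[0,d]$ is countable, $D_\mu$ has a fixed point.

If $\tau_\mu=\tau_L$, then $\mu$-almost everywhere $h_\mu$ lies in $[\tau_\mu'(1^+),\tau_\mu'(1^-)]$, which is the set of fixed points of $L$ ([Ng]; see [Ba, §1.1]). The same argument then gives the alternative in C(2).

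## 3. Building blocks

The basic object is a Cantor set of dimension $s$ split into continuum many fibres, each of full dimension $s$. Different fibres will receive different exponents.

**Lemma 2.** *For $0\le s<d$ there are a compact set $K=K(s)\subset B(0,1/4)$ and a continuous surjection $\pi:K\to\{0,1\}^{\mathbb N}$ with the following properties.*

1. *For $\varepsilon>0$ and $r\le R$, an $r$-separated subset of $K\cap B(x,R)$ has at most $C_\varepsilon(R/r)^{s+\varepsilon}$ points.*
2. *The set $K$ and every fibre of $\pi$ have dimension $s$.*
3. *There is $c\in(0,1/10)$ such that, for $p\in K$ and $r\le1$, some ball $B$ of radius $cr$ satisfies $3B\subset B(p,r/3)\setminus K$.*

*Proof.* Fix $t\in(s,d)$ and put $\theta=2^{-d/t}<1/2$. Take the self-similar Cantor set in $B(0,1/4)$ formed by the $2^d$ corner cubes of ratio $\theta$. It is coded by sequences of digits in $\{0,1\}^d$, and its gaps give property 3 for any subset.

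Define $K$ by restricting the $k$-th digit as follows.

- If $k$ is a square, the digit is $0$ or $e_1=(1,0,\dots,0)$.
- If $k$ is not a square and $\lfloor ks/t\rfloor>\lfloor(k-1)s/t\rfloor$, it is arbitrary.
- Otherwise it is $0$.

Let $\pi$ read the digits at square positions. Any $n$ consecutive positions contain $O(\sqrt n)$ squares and $ns/t+O(\sqrt n)$ free positions. Since $2^{ds/t}=\theta^{-s}$, this gives property 1. The uniform measure on a fibre gives mass at most $\theta^{ns-O(\sqrt n)}$ to each cube of generation $n$. The mass distribution principle gives property 2. ∎

It follows that $K$ is nowhere dense and has box dimension $s$. Fix numbers $\delta_m\le1/2$, decreasing to $0$, such that points of $K$ at distance less than $\delta_m$ have the same first $m$ digits under $\pi$.

A **labelling** is a map $\psi$ from finite binary words to $[0,\infty]$. Write $z|m$ for the prefix of $z$ of length $m$, and put
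$$\psi_*(z)=\liminf_{m\to\infty}\psi(z|m).$$
For a word $w=0^{n_1}1\cdots0^{n_k}1\,0^l$, put $\kappa(w)=(n_1,\dots,n_k)$, a finite sequence in $\mathbb N=\{0,1,\dots\}$. The next lemma is a form of Sierpiński's classical representation of analytic sets.

**Lemma 3.** *Every nonempty analytic set $A\subset[0,\infty]$ has a labelling $\psi$ with values in $A$ such that $\psi(z|m)$ converges for every $z$, and the range of $\psi_*$ is exactly $A$.*

*Proof.* Take a continuous surjection $\varphi:\mathbb N^{\mathbb N}\to A$ and put $\psi(w)=\varphi(\kappa(w)0^\infty)$. If $z$ has finitely many ones, $\psi(z|m)$ is eventually constant. Otherwise $\kappa(z|m)0^\infty$ converges in $\mathbb N^{\mathbb N}$, and every element of $\mathbb N^{\mathbb N}$ is such a limit. ∎

We call this a *labelling of $A$*. The function $\psi_*\circ\pi$ is a pointwise limit of continuous functions on $K$, so it is of Baire class one. Its level set at $h$ has dimension $s$ if $h\in A$, and is empty otherwise.

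**Lemma 4.** *Let $\sigma$ be upper semianalytic and let $J\subset[0,\infty]$ be a closed interval. Suppose that $\sigma$ takes the value $d$ on $J$, or that $J\cap\operatorname{dom}\sigma$ is uncountable. Then there is a $\mathbb Z^d$-periodic function $\bar g:\mathbb R^d\to J$ of Baire class one with $\dim\bar g^{-1}(h)\le\sigma(h)$ for every $h$.*

*Proof.* In the first case take a constant. In the second, the analytic set $J\cap\operatorname{dom}\sigma$ contains a homeomorphic copy of $(\{0,1\}^d)^{\mathbb N}$ [Ke, 29.1]. Compose this embedding with the binary expansion of $x$ modulo $1$, defined using half-open cubes. The level sets are countable. Preimages of open sets are countable unions of half-open cubes, hence $F_\sigma$. ∎

**Arrangements.** Suppose we are given countably many *types*, each with a parameter $s\in[0,d)$. List them so that each occurs infinitely often. In $\mathbb R^d$ or $\mathbb T^d$, choose open balls $U_n$ of radius at most $2^{-n}$ and similar copies $K_n\subset U_n$ of $K(s_n)$, in one of two ways.

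- In a **disjoint arrangement**, the $U_n$ are pairwise disjoint.
- In a **dense arrangement**, $U_n$ misses $K_1\cup\dots\cup K_{n-1}$, and every nonempty open set contains a $U_n$ of every type. This is possible because the $K_n$ are nowhere dense.

The set $Z=\limsup U_n$ misses every $K_n$ and has dimension at most $0$. It is empty in a disjoint arrangement.

Given $\sigma$, its **genuine types** are the rationals $s\in[0,d)$ with $\{\sigma\ge s\}\ne\emptyset$. Each is equipped with a labelling $\psi$ of $\{\sigma\ge s\}$.

**Lemma 5.** *Take an arrangement that includes all genuine types. Suppose that $g=\psi_*\circ\pi$ on each genuine piece $K_n$, that $g(Z)\subset\operatorname{dom}\sigma$, and that $g=\bar g$ elsewhere. Then $\dim g^{-1}(h)=\sigma(h)$ for all $h$. In a dense arrangement this holds within every nonempty open set.*

*Proof.* The set $Z$ and the background $\bar g$ contribute at most $\sigma(h)$. A genuine piece of type $s$ contributes $s$ if $s\le\sigma(h)$, and nothing otherwise. Take the countable supremum. ∎

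## 4. Proof of Theorem A

We use Jaffard's theorem ([J2]; see [Se, §2]): *if $g:\mathbb R^d\to[0,\infty]$ is the lower limit of a sequence of continuous functions, then $g=h_f$ for some continuous $f$.* We combine it with a classical fact, whose proof we include.

**Lemma 6.** *If $g:\mathbb R^d\to[0,\infty]$ and every set $\{g>t\}$ is $F_\sigma$, then $g$ is a lower limit of continuous functions.*

*Proof.* Enumerate the positive rationals as $(q_i)$. Write $\{g\le q_i\}=\bigcap_mV_{i,m}$, with open sets decreasing in $m$. For $i\le m$, put
$$W_{i,m}=\bigcap\{V_{l,m}:l\le m,\ q_l\ge q_i\}\supset\{g\le q_i\}.$$
Choose continuous functions $\chi_{i,m,k}:\mathbb R^d\to[0,1]$, $k\ge0$, vanishing outside $W_{i,m}$, such that at each point of $W_{i,m}$ only finitely many are nonzero and at least one equals $1$. Enumerate the triples $(i,m,k)$. For the $n$-th triple put
$$g_n=q_i\chi_{i,m,k}+n(1-\chi_{i,m,k}).$$

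If $g(x)\le q_i$, then $g_n(x)=q_i$ infinitely often. If $g(x)>q_l$, then for large $m$ the point $x$ lies in no $W_{i,m}$ with $q_i\le q_l$. Hence $g_n(x)\ge q_l$ for all but finitely many $n$. Thus $\liminf g_n=g$. ∎

Now let $\sigma$ satisfy conditions 1 and 2 of Theorem A. Take $\bar g$ from Lemma 4 with $J=[0,\infty]$. Arrange the genuine types densely if $\alpha=\min\operatorname{dom}\sigma$ exists, and disjointly otherwise. Define $g$ as in Lemma 5, with $g=\alpha$ on $Z$.

The complement of $Z$ is the union of the closed sets $F_N=\mathbb R^d\setminus\bigcup_{n>N}U_n$. Each $F_N$ splits into the closed sets $F_N\cap K_n$, $n\le N$, and a relatively open remainder. On each part, $g$ is of Baire class one. So $\{g>t\}\setminus Z$ is $F_\sigma$.

This set equals $\{g>t\}$ unless $Z\ne\emptyset$ and $t<\alpha$, in which case $\{g>t\}=\mathbb R^d$. Lemma 6 and Jaffard's theorem give a continuous $f$ with $h_f=g$, and Lemma 5 completes the proof. ∎

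## 5. Proof of Theorem C(1)

Prescribing the exponent does not control the scaling function. We therefore build the coefficients as products over scales, in the spirit of [BaS1].

**Lemma 7.** *Let $\gamma_k:\mathbb T^d\to[a,b]\subset(0,\infty)$ be $C2^k$-Lipschitz, and put $u_j=\gamma_1+\dots+\gamma_j$. Give each wavelet indexed by $\lambda\in\Lambda_j$ the coefficient $2^{-u_j(x_\lambda)}$, where $x_\lambda$ is the centre of $\lambda$. The resulting function $f$ is bi-Hölder, and uniformly in $j$ and $x$,*
$$\ell_{\lambda_j(x)}\asymp2^{-u_j(x)}.$$
*In particular, $h_f(x)=\liminf u_j(x)/j$.*

*Proof.* The function $u_j$ is $2C2^j$-Lipschitz, so it varies by $O(1)$ on $3\lambda$ for $\lambda\in\Lambda_j$. A dyadic cube in $3\lambda$ has generation $j'\ge j-1$, and then $u_{j'}\ge u_j-b$. This gives the upper bound for $\ell_\lambda$. The coefficient of $\lambda$ itself gives the lower bound. Now apply (1). ∎

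**Construction.** Put $J=\{L=d\}$ and $I_s=\{L\ge s\}$. These are compact intervals with $J\subset I_s\subset[a,b]$, and $\{\sigma\ge s\}\subset I_s$.

Take $\bar g$ from Lemma 4. It is the pointwise limit of $2^k$-Lipschitz functions $\bar g_k:\mathbb T^d\to J$. To get them, take Lipschitz approximants, starting with a constant, and repeat each sufficiently often.

Besides the genuine types, introduce **decoy types** $(s,h)$. Here $s\in[0,d)$ is rational and $h$ ranges over a countable dense subset of $I_s$. Decoys will affect the scaling function but not the spectrum.

Arrange all types densely if $\operatorname{dom}\sigma=[a,b]$, and disjointly otherwise. Choose integers $k_1<k_2<\cdots$ so large that:

- **(i)** the $2^{1-k_n}$-neighbourhood of $K_n$ lies in $U_n$;
- **(ii)** $\operatorname{dist}(K_n,K_m)>4\cdot2^{-\sqrt{k_n}}$ for $m<n$;
- **(iii)** for $k\ge k_n$, the $2^{-k}$- and $2^{1-k}$-neighbourhoods of $K_n$ have volume between $2^{-k(d-s_n+1/n)}$ and $2^{-k(d-s_n-1/n)}$.

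Define $2^k$-Lipschitz functions $G_{n,k}:\mathbb T^d\to I_{s_n}$ as follows.

For a genuine piece, choose integers $0=t_0<t_1<\cdots$ with $t_{m+1}/t_m\to\infty$. Take them so large that $x\mapsto\psi(\pi(x)|m)$ is $2^{t_m}$-Lipschitz on $K_n$ for every labelling with values in $[a,b]$. For $t_m\le k<t_{m+1}$, let $G_{n,k}$ be the McShane extension of this function, truncated to $I_{s_n}$.

For a decoy of type $(s,h)$, let $G_{n,k}\equiv h$ for $k\le k_n^2$, and $G_{n,k}=\bar g_k$ for $k>k_n^2$.

Put $\chi_{n,k}=0$ for $k<k_n$, and otherwise
$$\chi_{n,k}(x)=\min\{1,(2-2^k\operatorname{dist}(x,K_n))_+\}.$$
By (ii), for fixed $k$ these functions have disjoint supports. Hence
$$\gamma_k=\bar g_k+\sum_n\chi_{n,k}\,(G_{n,k}-\bar g_k)$$
is $C2^k$-Lipschitz. It takes values in $I_{s_n}$ where $\chi_{n,k}\ne0$, and in $J$ where all the $\chi_{n,k}$ vanish. Let $f$ be given by Lemma 7.

**The spectrum.** On $K_n$ we have $\gamma_k=G_{n,k}$ for $k\ge k_n$. Since $t_{m+1}/t_m\to\infty$, it follows that $h_f=\psi_*\circ\pi$ on each genuine piece. This holds even if the labels do not converge along branches.

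At every other point outside $Z$, we have $\gamma_k=\bar g_k$ for large $k$, by (i) and the definition of the decoys. So $h_f=\bar g$ there. On $Z$ the exponent lies in $[a,b]$. Lemma 5 gives $D_f=\sigma$, and homogeneity in the dense case.

**The bound $L_f\le L$.** Put
$$\eta(q)=\min_h\,(d+qh-L(h)),\qquad W_j=\sum_{k\le j}\big(d-L(\gamma_k)\big).$$
Then $-qu_j\le-j\eta(q)+W_j$. By Lemma 7,
$$2^{-dj}\sum_{\lambda\in\Lambda_j}\ell_\lambda^q\le C_q\,2^{-j\eta(q)}\int2^{W_j(x)}\,dx.\tag{2}$$

Suppose $W_j(x)>0$. Let $i\le j$ be the last scale at which some $\chi_{n,i}(x)$ is nonzero, and fix this $n$. Then $\chi_{n,k}(x)\ne0$ for all $k\in[k_n,i]$.

Suppose also that $\chi_{m,k}(x)\neq0$ with $m\ne n$ and $k\le i$. By disjointness of supports, $k<k_n$, and so $m<n$. Moreover $\operatorname{dist}(K_m,K_n)\le4\cdot2^{-k}$, so (ii) gives $k<\sqrt{k_n}\le\sqrt j$. Therefore
$$W_j(x)\le d\sqrt j+(d-s_n)i.$$

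By (iii) and the box dimension of each $K_n$, for every $\varepsilon>0$ the set $\{\chi_{n,i}\ne0\}$ has volume at most $C_\varepsilon2^{-i(d-s_n-\varepsilon)}$, with $C_\varepsilon$ independent of $n$. There are at most $j^2$ relevant pairs $(n,i)$. Thus
$$\int2^{W_j}\le1+C_\varepsilon\,j^2\,2^{d\sqrt j+\varepsilon j}.$$
By (2), $\eta_f\ge\eta$. Legendre duality gives $L_f\le L$.

**The bound $\rho_f\ge L$.** Let $K_n$ be a decoy of type $(s,h)$, and put $j=k_n^2$. On the $2^{-j}$-neighbourhood of $K_n$ we have $\gamma_k=h$ for $k_n\le k\le j$, so $u_j=jh+O(\sqrt j)$. By (iii), this neighbourhood meets at least $2^{j(s-1/n)}$ cubes of $\Lambda_j$.

Each type occurs infinitely often, so $\rho_f(h)\ge s$. By upper semicontinuity, $\rho_f\ge s$ on all of $I_s$. Hence $L\le\rho_f\le L_f\le L$. ∎

## 6. Proof of Theorems B and C(2)

We prove the two theorems together. Statements involving $L$, $I_s=\{L\ge s\}$ or $\tau=\tau_L$ are needed only for C(2). There we may assume $\operatorname{dom}L\ne\{0\}$, since otherwise a Dirac mass works.

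Let $\alpha=\inf\operatorname{dom}\sigma$, so that $\alpha\le d$. Let $\mathcal P$ be the set of probability measures with nowhere dense support contained in $B(0,1/2)$. For $\nu\in\mathcal P$ and $B=B(y,\rho)$, let $\nu^B$ be the image of $\nu$ under $x\mapsto y+\rho x$.

We track two estimates, each required for every $\varepsilon>0$ and all $r\le1$:
$$\sup_x\nu(B(x,r))\le C_\varepsilon r^{\alpha-\varepsilon},\tag{F}$$
$$S_\nu(q,r)\le C_{q,\varepsilon}\,r^{\tau(q)-\varepsilon}\qquad(q\in\mathbb Q).\tag{S}$$

### 6.1 A measure to carry the mass

Choose a set $E\subset\operatorname{dom}\sigma\cap[0,d]$ that is either a single fixed point of $\sigma$ or a Cantor set not containing $0$. For C(2), choose it among the fixed points of $L$. The hypotheses allow this.

**Lemma 8.** *There is $\nu\in\mathcal P$ with $D_\nu\le\sigma$ that satisfies (F) and (S).*

The Cantor case uses the fact that a spectrum can avoid the diagonal, a phenomenon found by Schmeling and Seuret [SS].

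*Proof.* If $E=\{0\}$, take a Dirac mass. Otherwise let $e:(\{0,1\}^d)^{\mathbb N}\to E$ be constant or a homeomorphism, as appropriate. Start from $B(0,1/2)$. Replace the cube coded by a word $w$ by its $2^d$ corner cubes of ratio
$$2^{-d/e(w0^\infty)}\Big(1-\frac1{|w|+2}\Big).$$
Give each cube of generation $n$ the mass $2^{-dn}$.

Let $x$ have code $\xi$. Its cube of generation $n$ has side $l_n=2^{-dn/e(\xi)+o(n)}$, uniformly in $\xi$. This cube is at distance at least $l_{n-1}/(n+1)$ from the others of its generation. Hence, uniformly,
$$\nu(B(x,r))=r^{e(\xi)+o(1)}.$$
So $h_\nu$ is either constantly equal to a fixed point of $\sigma$, or injective with values in $E$. In both cases $D_\nu\le\sigma$, and (F) holds.

Finally, $S_\nu(q,r)\le\sup_{x\in\operatorname{supp}\nu}\nu(B(x,r))^{q-1}$. Since $(q-1)h=qh-L(h)\ge\tau(q)$ for $h\in E$, we get (S). ∎

### 6.2 Gluing along a Cantor set

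We surround a set $K$ by small measures whose masses determine the exponents on $K$. There are two kinds of data:

- $K=K(s)$, with a finite-valued labelling satisfying $\psi\ge\beta>s$;
- $K=\{0\}$ and $s=0$, with a constant label $\beta\in[0,\infty)$.

Let $c$ be as in Lemma 2(3), which also holds for $K=\{0\}$, and put $r_i=c^i$ for $i\ge1$. Let $P_i$ be a maximal $r_i$-separated subset of $K$. For $p\in P_i$, choose a ball $B_{i,p}$ of radius $r_{i+1}$ with $3B_{i,p}\subset B(p,r_i/3)\setminus K$.

The balls $2B_{i,p}$ are pairwise disjoint. This is clear within a level. Those of level $i$ are at distance at least $r_{i+1}$ from $K$, while later ones lie within $r_{i+1}/3$ of $K$.

Let $m(i)$ increase from $0$ to infinity in steps of $0$ or $1$, so slowly that $r_i\le\delta_{m(i)}^{m(i)}$. Given measures $\nu_{i,p}\in\mathcal P$, let $\mu\in\mathcal P$ be the normalization of
$$\sum_i\sum_{p\in P_i}\omega_{i,p}\,\nu_{i,p}^{B_{i,p}},\qquad\omega_{i,p}=i^{-2}r_i^{\psi(\pi(p)|m(i))}.\tag{3}$$
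For $K=\{0\}$, the exponent in $\omega_{i,p}$ is $\beta$. The sum converges by Lemma 2(1). The support of $\mu$ is the union of $K$ and the supports of the summands. We also use the **truncations** of (3) to levels $i\le N$, again normalized.

**Lemma 9.**

1. *On the support of each summand, $h_\mu$ is the exponent of that summand. In the untruncated case, $h_\mu=\psi_*\circ\pi$ on $K$ (and $h_\mu(0)=\beta$ if $K=\{0\}$).*
2. *If all labels are at least $\alpha$, and the $\nu_{i,p}$ satisfy (F) with constants $C_\varepsilon r_i^{-\varepsilon}$, then $\mu$ satisfies (F).*
3. *If all labels lie in $I_s$, and the $\nu_{i,p}$ satisfy (S) with constants $C_{q,\varepsilon}r_i^{-\varepsilon}$, then $\mu$ satisfies (S). The constants are uniform over truncations and over labellings with values in $I_s\cap[\beta,\infty)$.*

*Proof.* Consider a ball $B(x,r)$ with $x\in\operatorname{supp}\mu$ and $r\le1$. Call it *inner* if $x\in B_{i,p}$ and $r\le r_{i+1}$, and *outer* otherwise. An inner ball meets only one summand.

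An outer ball is centred within $Cr$ of $K$. So it meets only balls $B_{i,p}$ with $r_i\le Cr$ and $|p-x|\le Cr$. Fix $s'\in(s,\beta)$. By Lemma 2(1),
$$\mu(B(x,r))\le C\sum_{r_i\le Cr}(r/r_i)^{s'}r_i^\beta\le Cr^\beta.\tag{4}$$
For $K=\{0\}$, the same bound follows from $\sum i^{-2}<\infty$.

For a lower bound, let $i'$ be the first level with $3r_{i'}\le r$. If $x$ belongs to a summand of level less than $i'$, the outer ball contains the whole support of that summand. Otherwise it contains some $B_{i',p}$. So for bounded labellings, outer balls satisfy
$$\mu(B(x,r))\ge r^{\sup\psi+o(1)}.\tag{5}$$

*Part 1.* The first assertion follows from the separation of the summands. For $K=\{0\}$, use (4) and (5).

Otherwise, let $x\in K$. The ball $B(x,2r_i)$ contains some $B_{i,p}$ with $|p-x|\le r_i$. For large $i$, its label is $\psi(\pi(x)|m(i))$. Since $m(i)$ takes every value, $h_\mu(x)\le\psi_*(\pi(x))$.

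Conversely, let $s'<t<\psi_*(\pi(x))$, and split the levels in (4) into two groups.

- If $Cr<\delta_{m(i)}$, all relevant labels equal $\psi(\pi(x)|m(i))$, which exceeds $t$ when $r$ is small. These levels contribute $O(r^t)$.
- Otherwise $r_i\le(Cr)^{m(i)}$. The entire level has weight $O(r_i^{\beta-s'})$, and $m(i)\to\infty$ as $r\to0$. These levels contribute $O(r^M)$ for every $M$.

Hence $h_\mu(x)\ge t$.

*Part 2.* Outer balls are handled by (4), with $\beta=\inf\psi$. An inner ball has mass at most $Cr_i^\alpha r_i^{-\varepsilon}(r/r_i)^{\alpha-\varepsilon}=Cr^{\alpha-\varepsilon}$.

*Part 3.* We have $qh-s\ge\tau(q)$ for $h\in I_s$. A packing contains at most $r^{-s-o(1)}$ outer balls. By (5), and by (4) with $\inf\psi$ in place of $\beta$, they contribute at most $r^{\tau(q)-o(1)}$.

Similarly, $\sum_{p\in P_i}\omega_{i,p}^q\le r_i^{\tau(q)-o(1)}$. So the inner balls contribute at most
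$$C\sum_{r_{i+1}\ge r}r_i^{\tau(q)-\varepsilon}\,r_i^{-\varepsilon}(r/r_i)^{\tau(q)-\varepsilon}\le Cr^{\tau(q)-2\varepsilon}.$$
All these estimates, and the normalizing constants, are uniform as stated. ∎

### 6.3 Assembly

Form the following countably many types of pieces. In each, every $\nu_{i,p}$ is the measure $\nu$ of Lemma 8.

- **(a)** For rationals $0\le s<d$ and $\beta>s$ such that $A=\{\sigma\ge s\}\cap[\beta,\infty]$ is nonempty, glue along $K(s)$ with a labelling of $A$. Replace any infinite label $\psi(w)$ by $d+|w|$. This does not change $\psi_*$, and all labels are at least $\min(\beta,d)>s$.
- **(b)** If $0\in\operatorname{dom}\sigma$, glue along $\{0\}$ with label $0$.
- **(c)** For C(2) only, add decoys. For rational $s\in[0,d)$ and $h$ in a countable dense subset of $I_s\cap(s,\infty)$, glue along $K(s)$ with constant label $h$, and truncate.

By Lemma 9(1), each piece has spectrum at most $\sigma$. Since $\sigma(h)\le\min(h,d)$, the supremum of their spectra is $\sigma$. All pieces satisfy (S), and those of types (a) and (b) satisfy (F).

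List the types so that each occurs infinitely often. Glue along $\{0\}$ with a label in $E$, placing the $n$-th piece at level $i_n$ and $\nu$ at all other levels.

Choose $i_1<i_2<\cdots$ so large that the relevant constants of the $n$-th piece are at most $r_{i_n}^{-1/n}$. For Theorem B, this means the constant in (F) with $\varepsilon=1/n$. For C(2), it means the constants in (S) with $\varepsilon=1/n$ and $q$ among the first $n$ rationals. These do not depend on truncation, so if the $n$-th piece is a decoy we may then truncate it at level $i_n^2$.

Call the result $\mu_0$. Lemma 9 gives $D_{\mu_0}=\sigma$, together with (F) in the setting of Theorem B and (S) in that of C(2). This proves the first assertion of Theorem B.

For C(2), estimate (S) gives $\tau_{\mu_0}\ge\tau$ on $\mathbb Q$. For the converse, fix a decoy type $(s,h)$ and let $n\to\infty$ along its occurrences. Let $r$ be the radius, in $\mu_0$, of the balls at the last level of the $n$-th piece. Then $r_{i_n}=r^{o(1)}$.

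Centre a ball of radius $r$ in the support of each summand of that level. This gives $r^{-s+o(1)}$ disjoint balls, each of mass $r^{h+o(1)}$. Hence $\tau_{\mu_0}(q)\le qh-s$.

The decoy parameters $(h,s)$ approximate every point of the graph of $L$. So $\tau_{\mu_0}\le\tau$, with equality on $\mathbb Q$. Since $\tau_{\mu_0}$ is monotone and $\tau$ is continuous, equality holds on $\mathbb R$. This proves Theorem C(2). ∎

### 6.4 Homogeneous measures

Assume $\alpha\in\operatorname{dom}\sigma$. Let $\mu_0\in\mathcal P$ have spectrum $\sigma$ and satisfy (F). We choose balls $B_n=B(y_n,\rho_n)$, and write $Y_n=\operatorname{supp}\mu_0^{B_n}$ and $F_n=Y_1\cup\dots\cup Y_n$.

Start with $B_1=B(0,1/2)$ and $m_1=1$. At step $n\ge2$, pick $x_n\in F_{n-1}$. By the usual enumeration, we can arrange that each point of a countable dense subset of each $Y_k$ is picked infinitely often.

Choose $y_n\notin F_{n-1}$ with $|y_n-x_n|<\rho_{n-1}/4$, and put $\Delta_n=\operatorname{dist}(y_n,F_{n-1})$. Take $\rho_n\le\Delta_n/2$ so small that $m_n=\rho_n^{\alpha+1/n}$ satisfies $m_n\le2^{-n}\Delta_n^n$ and
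$$m_n\,\mu_0^{B_n}(B(x,r))\le2^{-n}r^{\alpha-1/n}\qquad(x\in\mathbb R^d,\ r\le1).\tag{6}$$
This is possible. For $r\le\rho_n$, (F) bounds the left side by $C_{1/n}\rho_n^{2/n}r^{\alpha-1/n}$. For $r>\rho_n$, it is at most $\rho_n^{1/n}r^\alpha$.

Let $\mu$ be the normalization of $\sum m_n\mu_0^{B_n}$. By (6) for the tail and (F) for the initial terms, $h_\mu\ge\alpha$ everywhere.

Let $x\in Y_k$. The earlier sets $Y_n$ are at positive distance from $x$. A later $B_n$ meets $B(x,r)$ only if $\Delta_n\le2r$, and the least such $n$ tends to infinity as $r\to0$. So the other summands contribute $O(r^M)$ for every $M$. Thus $h_\mu$ agrees on $Y_k$ with the exponent of $\mu_0^{B_k}$.

Now let $x\in\operatorname{supp}\mu\setminus\bigcup Y_n$. Since $B_n\subset B(x_n,\rho_{n-1}/2)$, we have $0<\operatorname{dist}(x,F_n)\le\rho_n$ for all $n$. This distance therefore decreases strictly infinitely often. At each such $n$, we have $\operatorname{dist}(x,Y_n)\le\rho_n$, so $x\in2B_n$ and $\mu(B(x,3\rho_n))\ge C^{-1}\rho_n^{\alpha+1/n}$. Hence $h_\mu(x)=\alpha$. These points lie in $\limsup2B_n$, which has dimension at most $0\le\sigma(\alpha)$.

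So $D_\mu=\sigma$. Every open set meeting the support contains some $B_n$, so $\mu$ is homogeneous.

### 6.5 Full support

Assume also that $\sigma(d)=d$ and $[\alpha,d]\subset\operatorname{dom}\sigma$. Build $\mu_0$ with $E=\{d\}$, so that it is nonatomic.

We choose new balls $B_n=B(y_n,\rho_n)$, with $Y_n$ and $F_n$ as above. We also choose continuous functions $v_n:\mathbb R^d\to[0,1]$ that equal $1$ outside $B_n$ and vanish exactly on $Y_n$, to infinite order. Put $R_n=10^n\rho_n$ and $B_n^*=B(y_n,R_n)$. By taking $\rho_n$ small, we ensure that:

- $B_n^*$ lies in the $n$-th set of a countable base of $(0,1)^d$ and misses $F_{n-1}$;
- $R_n\le2^{-n}$ and $\rho_n\le\rho_{n-1}/2$;
- $v_1\cdots v_{n-1}\ge R_n^{1/n}$ on $B_n^*$.

Choose $0<m_n\le2^{-n}\rho_n^n$ satisfying (6). With $v=\prod v_n$, let $\mu$ be the normalization of
$$v\,\mathbf 1_{[0,1]^d}\,dx+\sum_nm_n\mu_0^{B_n}.$$
As before, $h_\mu\ge\alpha$. The set $Z=\limsup B_n^*$ misses every $Y_k$ and has dimension at most $0$.

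Let $x\in[0,1]^d\setminus Z$. For large $n$, the ball $B_n$ meets $B(x,r)$ only if $\rho_n\le r/(10^n-1)$. These balls have total volume $o(r^d)$, and their weights $m_n$ sum to $O(r^M)$ for every $M$. So the exponent on $Y_k$ is that of $\mu_0^{B_k}$, and it is $d$ at all other points outside $Z$.

On at least half of $B_n^*$ we have $v\ge R_n^{1/n}$. So $\alpha\le h_\mu\le d$ on $Z$.

Thus $\mu$ has support $[0,1]^d$ and has spectrum $\sigma$ in every open set meeting it. Theorem B is proved. ∎

## 7. Proof of Theorem D

A *tree* is a set $T$ of finite sequences of natural numbers that is closed under taking prefixes. Trees form a compact space in the product topology. The set of trees having an infinite branch is complete analytic, and hence not coanalytic [Ke, 27.1].

It therefore suffices, in each case, to construct a continuous map that sends trees with an infinite branch into $\mathcal M$ and all other trees into $\mathcal N$.

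Call a binary word $w$ **active** if it ends in $1$ and $\kappa(w)\in T$. Some binary sequence has infinitely many active prefixes if and only if $T$ has an infinite branch.

Let $w'$ and $w''$ be the subwords of $w$ at odd and even positions, and use the same notation for infinite sequences. For a labelling $\psi$ of a set $A$ as in Lemma 3, define
$$\psi^T(w)=\begin{cases}\psi(w')&\text{if }w''\text{ is active},\\ \max(\psi(w'),h_0)&\text{otherwise.}\end{cases}$$
Since $\psi$ converges along branches, $\psi^T_*(z)=\psi_*(z')$ if $z''$ has infinitely many active prefixes. Otherwise $\psi_*^T(z)=\max(\psi_*(z'),h_0)$. Consequently:

- if $T$ has an infinite branch, the range of $\psi^T_*$ contains $A$;
- if not, $\psi^T_*\ge h_0$, and its range contains $A\cap[h_0,\infty]$.

**Case 1.** Run the construction of Section 5 with $\sigma=L$, $\bar g\equiv h_0$ and a disjoint arrangement. Replace each labelling $\psi$ by $\psi^T$, and call the result $f_T$.

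The labels still lie in $I_s$, which is all that the computation of $\rho_f$ and $L_f$ used. So $\rho_{f_T}=L_{f_T}=L$ for every $T$. If $T$ has an infinite branch, then $D_{f_T}\ge s$ on $I_s$ for all rational $s\in[0,d)$, so $D_{f_T}=L$. Otherwise $h_{f_T}\ge h_0$ everywhere.

Each wavelet coefficient depends on finitely many coordinates of $T$, and those of generation $j$ are at most $2^{-aj}$. Hence $T\mapsto f_T$ is continuous in the uniform norm.

**Case 2.** Use a dense arrangement, and leave the labellings with $s=0$ unchanged. If $T$ has an infinite branch, the spectrum is $L$ in every nonempty open set.

Otherwise, exponents below $h_0$ occur only on $Z$ and on the pieces with $s=0$. The spectrum in every nonempty open set is then $0$ on $[a,h_0)$ and $L$ on $[h_0,b]$.

**Case 3.** Run the construction of Section 6.3 with $\sigma=L$ and $E=\{h_0\}$, replacing $\psi$ by $\psi^T$ in the pieces of type (a). There is no piece of type (b), since $a>0$.

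The labels remain in $I_s\cap[\beta,\infty)$. Indeed, if a label is raised to $h_0$, then $L(h_0)=h_0>\beta>s$. By the uniformity in Lemma 9(3), the levels $i_n$ can be chosen independently of $T$. So the resulting measure $\mu_T$ always has $\tau_{\mu_T}=\tau_L$.

By Lemma 9(1), $\mu_T\in\mathcal M$ if $T$ has an infinite branch, and $\mu_T\in\mathcal N$ otherwise. The weights in (3) depend continuously on $T$ and are uniformly summable, so $T\mapsto\mu_T$ is continuous.

**Case 4.** Adjoin to $T$ all sequences of length at most one. This does not affect the existence of an infinite branch, and it makes every word $0^{m-1}1$ active.

Place $K=K(s)$ in $\mathbb T$, and let $K_w$ be the set of points whose image under $\pi$ begins with $w$. Choose $j_1<j_2<\cdots$ so that $2^{-j_m}\le\delta_m^m$ and $K_{0^{m-1}1}$ meets at least $2^{j_m(s-1/m)}$ intervals of $\Lambda_{j_m}$.

Give $\lambda\in\Lambda_{j_m}$ the coefficient $2^{-\alpha j_m}$ if it meets $K_w$ for some active word $w$ of length $m$. Let all other coefficients be zero. This defines an $\alpha$-sparse series $f_T$ depending continuously on $T$. Formula (1) still applies, since it holds for all uniformly Hölder functions [J3].

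The choice of $j_m$ gives $\rho_{f_T}(\alpha)\ge s$. A leader $\ell_\lambda$ vanishes unless $3\lambda$ meets $K$, so equality holds.

If $x\in K$ and $\pi(x)$ has infinitely many active prefixes, then $h_{f_T}(x)=\alpha$. Any other point $x$ is, for all large $m$, at distance at least $\delta_m$ from every $K_w$ with $w$ active of length $m$. So for large $j$, a nonzero coefficient of generation $j_m$ inside $3\lambda_j(x)$ forces $\delta_m\le2^{1-j}$. That coefficient is then at most $2^{(1-j)\alpha m}$. Since $j_m\ge j-1$, we have $m\to\infty$ as $j\to\infty$, and so $h_{f_T}(x)=\infty$.

Thus $D_{f_T}(\alpha)=s$ if $T$ has an infinite branch, and $h_{f_T}\equiv\infty$ otherwise. ∎

**Remark.** The one-sided form of Theorem D is unavoidable, because $f\mapsto\dim\{h_f>t\}$ is Borel on $C(\mathbb T^d)$. Indeed, the compact sets $F_{h,M}$ of Lemma 1 depend upper semicontinuously on $f$, and their dimensions are determined by finite covers with rational balls. So the size of the set where a function is smoother than a given threshold can be computed by limiting procedures. The size of the set where it is rougher cannot.
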